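\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\spin}{\operatorname{spin}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title[Brieskorn spheres and the Dirac operator]{Linear independence of the Brieskorn spheres $\Sigma(p,q,pqn+1)$ and the Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for any coprime $p,q\ge 2$, the Brieskorn spheres $\Sigma(p,q,pqn+1)$ with $n$ odd are linearly independent in the homology cobordism group. The main step uses the $\spin^c$ Dirac operator to show that the Wu class of every negative definite filling of such a sphere has non-zero relative Donaldson invariant modulo two.
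\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}
The non-trivial homology spheres obtained by surgery on the $(p,q)$ torus knot fall, up to orientation, into two families, $\Sigma(p,q,pqn-1)$ and $\Sigma(p,q,pqn+1)$ with $n\ge 1$. Furuta \cite{Fur} and Fintushel and Stern \cite{FS1} proved in 1990 that the first family is linearly independent in the integral homology cobordism group $\Theta^3_H$. Much less is known about the second. Its members $\Sigma(2,3,13)$ and $\Sigma(2,3,25)$ bound contractible manifolds \cite{AK,Fic}, while Saveliev \cite{Sav} showed that each member with odd $n$ has infinite order. Whether the members with odd $n$ are independent has remained open; see \cite{Savk} for a survey of the subject.

The difficulty is that $\Sigma(p,q,pqn+1)$ bounds definite manifolds of both signs. Consequently, the instanton invariants of Fr{\o}yshov \cite{Fro}, Daemi \cite{Dae}, and Nozaki, Sato, and Taniguchi \cite{NST} do not distinguish it from $S^3$. Local equivalence in Seiberg--Witten and Heegaard Floer theories gives independence results when $p$ and $q$ vary \cite{DS}, but it assigns one and the same class to all of the spheres $\Sigma(2,3,12k+7)$; see \cite{Sto,DS}. To our knowledge, even $\Sigma(2,3,7)$ and $\Sigma(2,3,19)$ have not been told apart in $\Theta^3_H$.

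\begin{theorem}\label{T:main}
Let $p,q\ge 2$ be coprime. Then the homology spheres
\[
\Sigma(p,q,pqn+1),\quad n=1,3,5,\ldots,
\]
are linearly independent in $\Theta^3_H$. They remain so when taken together with all of the spheres $\Sigma(p,q,pqn-1)$, $n\ge 1$.
\end{theorem}

For example, the spheres $\Sigma(2,3,r)$ with $r\ne 1\bmod 12$ are linearly independent. The differences $\Sigma(2,3,12k+7)\,\#-\Sigma(2,3,7)$ thus generate a copy of $\Z^\infty$ on which all of the invariants mentioned above are trivial. We make no claim about $\Sigma(p,q,pqn+1)$ with $n$ even.

Theorem \ref{T:wu} below has a parallel in the paper of Ruberman and Saveliev \cite{RS}. They study the $\bar\mu$--invariant of a Seifert fibered homology sphere by means of the Dirac operator for the $\spin^c$ structure dual to the Wu class of a plumbing, and find that the index of this operator is the same for all plumbings. We will use the same operator on an arbitrary negative definite filling, and couple it to a family of instantons. The outcome is again a statement about the Wu class that holds for all fillings at once.

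Call a smooth compact connected oriented 4-manifold $P$ \emph{definite} if $H_1(P;\Z)=0$ and $b^+(P)=0$. By a \emph{Wu class} we will mean any characteristic class $w\in H_2(P;\Z)$; it is unique modulo 2 when $\p P$ consists of homology spheres. Let $D_P$ denote the relative Donaldson invariant of degree one. This is a homomorphism from $H_2(P;\Z)$ to the instanton Floer homology of $\p P$, and its definition will be recalled in Section \ref{S:rel}.

\begin{theorem}\label{T:wu}
Let $Y=\Sigma(p,q,pqn+1)$ with $n$ odd, oriented as the link of a singularity. Then $D_P(w)\ne 0\bmod 2$ for every definite manifold $P$ with $\p P=Y$ and every Wu class $w$ of $P$.
\end{theorem}

The Chern--Simons filtration converts this non-vanishing into a number, which grows strictly with $n$, and Theorem \ref{T:main} will follow. The way of passing from a filtration to linear independence is borrowed from \cite{Dae,NST}. The proof of Theorem \ref{T:wu} adapts Donaldson's argument \cite{D1} about spin manifolds with $b^+=1$ to a manifold only half of which is spin. Related mod 2 phenomena were studied by Fintushel and Stern \cite{FS2}, Akbulut, Mrowka, and Ruan \cite{AMR}, and Sasahira \cite{Sas}.

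Section \ref{S:rel} collects the properties of $D_P$ that we need. Sections \ref{S:cap} and \ref{S:dirac} supply the topological and the index theoretic input for Theorem \ref{T:wu}, which is proved in Section \ref{S:wu}. Theorem \ref{T:main} is proved in Section \ref{S:main}. We will freely use the transversality, compactness, and gluing theorems for instantons found in \cite{DK,D3}. Throughout, $K$ is the right-handed $(p,q)$ torus knot and $Y_n=\Sigma(p,q,pqn+1)$ is the result of $-1/n$ surgery on $K$.


\section{The relative invariant}\label{S:rel}
In this section, $Y$ is a Brieskorn homology sphere $\Sigma(a_1,a_2,a_3)$ with either orientation and a fixed metric. According to \cite{FS1}, it carries finitely many irreducible flat $SU(2)$ connections, they are all non-degenerate, and their Floer indices all have the same parity.

Let $P$ be a definite manifold with $\p P=Y$, and attach to it a cylindrical end. An $SU(2)$ connection $A$ with irreducible flat limit $\alpha$ has energy and index
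\begin{equation}\label{E:ind}
\kappa(A)=\frac 1{8\pi^2}\int\operatorname{tr}\,(F_A\wedge F_A),\qquad
\ind A=8\kappa(A)-\frac 32+\frac 12\,\rho(\alpha).
\end{equation}
Here, $\rho(\alpha)$ is the difference of the $\eta$--invariants of the odd signature operator twisted by $\ad\alpha$ and by the trivial connection \cite{APS}. The energy is determined modulo $\Z$ by the Chern--Simons invariant of $\alpha$. Denote by $\RR(Y)$ the set of those $\alpha$ for which the index can take the value 2, and by $\kappa(\alpha)$ the corresponding energy. Neither depends on $P$. Reversing the orientation of $Y$ changes the signs of $\rho$ and of the Chern--Simons invariant, so that the indices for $Y$ and $-Y$ add up to $-3$ modulo 8. They therefore have opposite parities, and
\begin{equation}\label{E:parity}
\RR(Y)\ne\varnothing\quad\text{implies}\quad\RR(-Y)=\varnothing.
\end{equation}

As usual, we make the moduli spaces regular by choosing generic metrics and small holonomy perturbations; see \cite{D2,D3}. The perturbations are chosen to vanish near the trivial connection, and those on $\R\times Y$ to vanish near all of the flat connections. Solutions of the perturbed equations will still be called instantons.

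All of our compactness arguments will use the same count. A sequence of instantons of fixed index, possibly on a manifold with a neck whose length tends to infinity, has a subsequence converging to a chain of instantons together with some bubbles. Assign weight 8 to each bubble, counted with multiplicity. Define the \emph{weight} of an instanton in the chain to be its index, increased by 3 if it has an outgoing end with trivial limit. The weights then add up to the original index. On definite manifolds and on cylinders, they obey the following bounds:
\begin{itemize}
\item the trivial connection has weight 0;
\item an irreducible instanton has weight at least 0, and at least 3 if its outgoing limit is trivial;
\item a non-constant instanton on a cylinder has weight at least 1;
\item a non-trivial reducible instanton has weight at least 8.
\end{itemize}
The last bound holds because a reducible has trivial limits and splits as $L\oplus L^{-1}$, so that its weight is $-8\,c_1(L)^2$.

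Represent $x\in H_2(P;\Z)$ by an embedded surface. The Dirac operator of that surface has a determinant line bundle $\LL_x$ with $c_1(\LL_x)=\mu(x)$ over the space of irreducible connections on the compact manifold $P$. This bundle extends over a small neighborhood $U$ of the trivial connection and has a preferred trivialization there; see \cite[Section 5.2]{DK}. Let $V_x$ be the zero set of a generic section that equals 1 on $U$. For $\alpha\in\RR(Y)$, let $\M(P,\alpha)$ be the oriented two-dimensional moduli space with limit $\alpha$, and define
\[
D_P(x)=\sum_{\alpha\in\RR(Y)}\#\,(\M(P,\alpha)\cap V_x)\cdot\alpha .
\]
This is an element of the free abelian group on $\RR(Y)$, which is a Floer homology group because the Floer differential vanishes. The first two lemmas below are standard.

\begin{lemma}\label{L:def}
The sets $\M(P,\alpha)\cap V_x$ are finite. The element $D_P(x)$ is linear in $x$ and is independent of the choices made on $P$, those on $Y$ being fixed.
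\end{lemma}

\begin{proof}
The limit of a sequence in $\M(P,\alpha)\cap V_x$ has total weight 2, hence it contains neither bubbles nor non-trivial reducibles. Its component on $P$ then lies in $V_x$, so it is irreducible and has index at least 2. This leaves no weight for other components, and the sequence converges.

In a generic one-parameter family of choices, the component on $P$ has index at least 1. The only possible degeneration is the breaking off of an index one trajectory between irreducible flat connections, and there are none of those by parity. This proves independence. Linearity follows by using the product section of $\LL_{x+y}=\LL_x\otimes\LL_y$.
\end{proof}

\begin{lemma}\label{L:sphere}
If $x$ is represented by a smoothly embedded sphere of square $-1$ or $-2$ then $D_P(x)=0$.
\end{lemma}

\begin{proof}
The reflection in $x$ is induced by a diffeomorphism $f$ supported near the sphere. To find the effect of $f$ on the orientation of $\M(P,\alpha)$, close $P$ up by any fixed manifold and use excision. On a closed manifold, a diffeomorphism preserves the orientations of $SU(2)$ moduli spaces whenever it preserves the orientation of $H^1\oplus H^2_+$; see \cite{D2}. This is the case for a reflection in a class of negative square. Therefore, $D_P(x)=D_P(f_*x)=-D_P(x)$ in a free abelian group.
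\end{proof}

Define the \emph{level} $\ell(P,x)$ as the smallest value of $\kappa(\alpha)$ among those $\alpha$ whose coefficient in $D_P(x)$ is odd, and set $\ell(P,x)=\infty$ if there are none. The level depends only on $x$ modulo 2, and
\begin{equation}\label{E:sum}
\ell(P,x+y)\;\ge\;\min\,\{\ell(P,x),\,\ell(P,y)\}.
\end{equation}

\begin{lemma}\label{L:mono}
Let $C$ be a definite cobordism from $Y$ to another Brieskorn sphere $Y'$, and let $x\in H_2(P;\Z)$. Then, for sufficiently small perturbations,
\[
\ell(P\cup C,x)\;\ge\;\ell(P,x).
\]
The inequality is strict if $C$ is simply connected and $\ell(P,x)$ is finite.
\end{lemma}

\begin{proof}
Stretch $P\cup C$ along $Y$ and consider a sequence in $\M(P\cup C,\alpha')\cap V_x$. As in Lemma \ref{L:def}, the limit on $P$ lies in $V_x$ and takes up all of the weight. It therefore belongs to $\M(P,\alpha)\cap V_x$ for some $\alpha\in\RR(Y)$, and the only other component of the limit is an index zero instanton on $C$. Let $m(\alpha,\alpha')$ be the signed count of such instantons. The gluing theorem gives
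\[
\langle D_{P\cup C}(x),\alpha'\rangle=\sum_{\alpha\in\RR(Y)}\langle D_P(x),\alpha\rangle\cdot m(\alpha,\alpha').
\]

If the left hand side is odd then there is an $\alpha$ with odd coefficient in $D_P(x)$, and an instanton on $C$ of energy $\kappa(\alpha')-\kappa(\alpha)$. This energy is at least $-\epsilon$, where $\epsilon$ tends to zero with the perturbations. Since there are only finitely many pairs $(\alpha,\alpha')$, we conclude that $\kappa(\alpha')\ge\kappa(\alpha)$. This proves the inequality. When applied to $C=[0,1]\times Y$, it also shows that the level does not depend on the small perturbation on $Y$.

Suppose now that the two levels are equal and finite. Then $C$ carries instantons of energy zero with irreducible limits for a sequence of perturbations tending to zero. A subsequence converges to a flat connection on $C$ with the same limits, there being no energy available for bubbling or breaking. In particular, $C$ is not simply connected.
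\end{proof}


\section{The spin cap}\label{S:cap}
Spin manifolds with small $b^+$ bounding surgeries on torus knots were used by Saveliev \cite{Sav}. We will give a direct construction of the one that we need. The idea is to absorb the spheres that make up the Wu class of a plumbing into a 2-handle.

\begin{lemma}\label{L:cap}
If $n$ is odd then $-Y_n$ bounds a smooth simply connected spin manifold $Z$ with $b^+(Z)=1$ and $b_2(Z)\ge 4$.
\end{lemma}

\begin{proof}
Denote by $X_m$ the trace of the $m$--surgery on $K$. According to Moser \cite{Mos}, $\p X_{pq}$ is a connected sum of two lens spaces of orders $p$ and $q$. Hence $-\p X_{pq}$ bounds the boundary sum $Q$ of two linear plumbings whose spheres $v$ have squares $-k_v\le -2$. The closed manifold $X'=X_{pq}\cup Q$ is simply connected and has $b^+=1$. Let $c$ generate $H_2(X_{pq})$. Since $H_1(Q)=0$, intersection with $c$ gives an exact sequence
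\[
0\longrightarrow H_2(Q)\longrightarrow H_2(X')\longrightarrow\Z\longrightarrow 0.
\]
If $w$ is a Wu class of $X'$ then $(w-c)\cdot c$ is even, so that $w-c$ is congruent modulo 2 to a class in $H_2(Q)$. In other words, there is a set $J$ of plumbing spheres such that
\[
c+\sum_{v\in J}\,v
\]
is characteristic in $X'$.

Pairing this class with $v\in J$ shows that $v$ has an even number of neighbors in $J$. Since the plumbing graph is a forest, no two spheres of $J$ are adjacent. An easy induction shows that a linear plumbing has determinant at least $1+\sum\,(k_v-1)$ in absolute value. Any set of pairwise non-adjacent vertices in it outnumbers its complement by at most one, hence the sum of $k_v$ over such a set does not exceed the determinant. It follows that
\[
d=\Big(c+\sum_{v\in J}v\Big)^2=pq-\sum_{v\in J}k_v\;\ge\;pq-p-q\;>\;0 .
\]

Represent $c$ by the union of the cone on $K$ and the core of the 2-handle. Tube this sphere to the spheres in $J$, and blow up $d$ of its smooth points. We obtain a simply connected manifold $X''$ with $b^+=1$ and $b^-\ge 3$, and in it a characteristic sphere $F$ of square zero whose regular neighborhood is $X_0$. Let $Z_0$ be the complement of this neighborhood. An exceptional sphere meets $F$ once, so the meridian of $K$ bounds a disc in $Z_0$ with relative framing $-1$. In particular, $Z_0$ is simply connected. The group $H_2(Z_0)=F^{\perp}$ carries an even form because $F$ is characteristic.

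The manifold $Y_n$ is obtained from $\p X_0$ by $n$--surgery on the meridian of $K$. Attaching a 2-handle to $Z_0$ along that meridian with framing $-n$ therefore gives a simply connected manifold $Z$ with $\p Z=-Y_n$. The core of the handle and the above disc form a sphere $s$ with $s\cdot s=-n-1$ and $s\cdot F=\pm 1$, and $H_2(Z)=F^\perp\oplus\Z s$. As $n$ is odd, the intersection form of $Z$ is even. It is the orthogonal sum of the hyperbolic plane spanned by $F$ and $s$ and of the negative definite form $F^\perp/F$, whose rank is $b^-(X'')-1\ge 2$.
\end{proof}

For the trefoil, $X''$ is the rational elliptic surface, $F$ is a cusp fiber, and the intersection form of $Z$ is $-E_8\oplus H$.


\section{The Dirac operator}\label{S:dirac}
Let $X$ be a closed oriented smooth 4-manifold with $H_1(X;\Z)=0$ and Wu class $w$. Denote by $\B^*$ the space of gauge equivalence classes of irreducible $SU(2)$ connections on $X$ with $c_2=2$. If $\mathbb P\to\B^*\times X$ is the universal $SO(3)$ bundle then $c_1(\LL_w)=\mu(w)=-\frac14\,p_1(\mathbb P)/w$. The following divisibility is of the kind studied in \cite{AMR}.

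\begin{lemma}\label{L:even}
For any closed oriented surface $B$ and any map $B\to\B^*$, the integer $\langle\mu(w),[B]\rangle$ is even.
\end{lemma}

\begin{proof}
Pull $\mathbb P$ back to $B\times X$. The class $w_2(\mathbb P)$ vanishes on $X$, and $H^1(X;\Z/2)=0$, hence $w_2(\mathbb P)$ is the reduction of a class $b\in H^2(B;\Z)$. Lift $\mathbb P$ to a $U(2)$ bundle $\mathbb E$ with $c_1(\mathbb E)=b$. Then
\[
\ch(\mathbb E)=\Big(1+\frac b2\Big)\Big(2+\frac14\,p_1(\mathbb P)\Big).
\]
Endow $B$ with a spin structure and $X$ with the $\spin^c$ structure whose determinant bundle $L$ is dual to $w$. The index theorem for the Dirac operator on $B\times X$ coupled to $\mathbb E$, together with $\langle p_1(\mathbb P),[X]\rangle=-8$, gives
\begin{align*}
\ind D^+_{L,\mathbb E}(B\times X)&=\int_{B\times X}\ch(\mathbb E)\,e^{c_1(L)/2}\,\hat A(X)\\
&=-\frac12\,\langle\mu(w),[B]\rangle+\langle b,[B]\rangle\cdot\Big(\frac{w\cdot w-\sign(X)}8-1\Big).
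\end{align*}
The fraction in the last term equals $\ind D^+_L(X)$ and is an integer. The result follows.
\end{proof}

Given a point $y\in X$ and an oriented frame of $\Lambda^+_y$, one can graft a concentrated standard instanton into the product connection, changing the latter only in a small ball around $y$. Do this at two distinct points $y$ and $z$. Keep the frame at $z$ fixed and let the frame at $y$ run over a generator of $\pi_1(SO(3))$. This defines a loop $\gamma_{y,z}$ in $\B^*$. If the two balls miss the surface representing $w$ then all of the connections in the loop are trivial on that surface, and $\LL_w$ has its preferred trivialization over $\gamma_{y,z}$.

\begin{lemma}\label{L:odd}
Suppose that the intersection form of $X$ is odd. Then $\LL_w$ has odd relative Chern number on any compact oriented surface in $\B^*$ with boundary $\gamma_{y,z}$.
\end{lemma}

\begin{proof}
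By Lemma \ref{L:even}, it is enough to check this for one such surface. Choose a connected oriented surface $S\subset X$ of odd self-intersection which passes through $y$ and misses $z$. The bundle $\Lambda^+$ has a frame over $S-\{y\}$. Since $w_2(\Lambda^+)=w_2(X)$ is non-zero on $S$, this frame traces a generator of $\pi_1(SO(3))$ on a small circle around $y$. Keep the instanton at $z$ fixed, and let the other one move over $S$ using this frame. We obtain a surface in $\B^*$ with boundary $\gamma_{y,z}$.

The bundle $\mathbb P$ of this family is trivialized away from the centers of the two instantons, and the relative class $-\frac14\,p_1(\mathbb P)$ is dual to the locus of the centers. The relative Chern number of $\LL_w$ is therefore $\pm\,S\cdot w$, which is congruent to $S\cdot S$ modulo 2.
\end{proof}


\section{Proof of Theorem \ref{T:wu}}\label{S:wu}
Suppose that $D_P(w)=0\bmod 2$. We may assume that the intersection form of $P$ is odd. Indeed, if it is even, replace $P$ by $P\,\#\,\overline{\mathbb{CP}}{}^2$. The Wu class is then represented by the exceptional sphere, and its invariant vanishes by Lemma \ref{L:sphere}.

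Let $Z$ be as in Lemma \ref{L:cap}, and form $X=P\cup Z$. Then $H_1(X;\Z)=0$ and $b^+(X)=1$. Since $Z$ is spin, $w\in H_2(P;\Z)$ is a Wu class of $X$. The mod 2 intersection form of $Z$ is symplectic of rank at least four, hence there are oriented surfaces $\Sigma_1,\ldots,\Sigma_4\subset Z$ in general position such that
\begin{equation}\label{E:pf}
(\Sigma_1\cdot\Sigma_2)(\Sigma_3\cdot\Sigma_4)+(\Sigma_1\cdot\Sigma_3)(\Sigma_2\cdot\Sigma_4)+(\Sigma_1\cdot\Sigma_4)(\Sigma_2\cdot\Sigma_3)=1\bmod 2.
\end{equation}

Choose generic divisors $V_i$ representing $\mu(\Sigma_i)$ and avoiding the trivial connection. They are defined by restricting connections to small neighborhoods of the $\Sigma_i$, no three of which have a common point. The moduli space $\M$ of instantons on $X$ with $c_2=2$ has dimension $16-6=10$, so that
\[
N=\M\cap V_1\cap V_2\cap V_3\cap V_4
\]
is an oriented surface. We give $X$ a generic metric with a long neck along $Y$. Holonomy perturbations are only used on $P$ and on the neck, since $Z$ is simply connected. We will compute the parity of $\#\,(N\cap V_w)$ in two ways.

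\begin{lemma}\label{L:neck}
If the neck is sufficiently long then the restriction to $P$ of every element of $N$ either is irreducible or lies in $U$. The set $N\cap V_w$ is finite and has an even number of points.
\end{lemma}

\begin{proof}
Consider the limit of a sequence of elements of $N$ as the length of the neck tends to infinity. Its total weight is 10. Let $A_P$ and $A_Z$ be its components on $P$ and $Z$, and let $j$ be the number of bubbles in $Z$. Then $A_Z$ lies in at least $4-2j$ of the divisors $V_i$. Since $b^+(Z)=1$ and the metric is generic, $A_Z$ is either irreducible or trivial.

If $A_Z$ is irreducible then it carries, together with the $j$ bubbles, weight at least $2(4-2j)+8j=8+4j$. Hence $j=0$, and $A_Z$ has weight at least 8. If $A_Z$ is trivial then it has weight $-6$ and lies in none of the $V_i$. Hence $j=2$, and $A_Z$ together with the bubbles has weight 10. In both cases, the rest of the limit has weight at most 2. There are thus no bubbles outside of $Z$, and $A_P$ is irreducible or trivial. This proves the first assertion.

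If the sequence lies in $V_w$ then so does $A_P$, which must then have index at least 2. The limit therefore consists of just two instantons,
\[
A_P\in\M(P,\alpha)\cap V_w\quad\text{and}\quad A_Z\in\M(Z,\alpha)\cap V_1\cap V_2\cap V_3\cap V_4,
\]
where $\alpha\in\RR(Y)$ and $\M(Z,\alpha)$ is the eight-dimensional moduli space with limit $\alpha$. The second intersection is compact by the same count with total weight 8; let $\phi(\alpha)$ be the number of its points. The gluing theorem now implies that $N\cap V_w$ is finite and cut out transversely, and that
\[
\#\,(N\cap V_w)=\sum_{\alpha\in\RR(Y)}\langle D_P(w),\alpha\rangle\cdot\phi(\alpha)=0\bmod 2.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:ends}
The set $N\cap V_w$ has an odd number of points.
\end{lemma}

\begin{proof}
Keep the length of the neck fixed, and consider a divergent sequence in $N$. It cannot develop exactly one bubble, since the limit would lie in a two-dimensional moduli space and in at least two of the $V_i$. It therefore develops two bubbles, and the limit has $c_2=0$. This limit is trivial because $H_1(X;\Z)=0$ and the irreducible solutions, which have index $-6$, are removed by the perturbation. The bubbles must then be located near points
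\[
y\in\Sigma_i\cap\Sigma_j\quad\text{and}\quad z\in\Sigma_k\cap\Sigma_l,\quad\text{where}\quad\{i,j,k,l\}=\{1,2,3,4\}.
\]
By \eqref{E:pf}, the number of such unordered pairs $\{y,z\}$ is odd.

Far enough along the sequence, the connections are close to the trivial one on $P$ and on the neck, so they solve the unperturbed equation. We can thus use Donaldson's description of these ends; see \cite{D1} and \cite[Sections 8.2 and 8.3]{DK}. It states that, when $b^+(X)=1$, the part of $N$ associated with a pair $\{y,z\}$ can be cut off along a closed 1-manifold which is homologous to $\gamma_{y,z}$ in the space of connections concentrated near $y$ and $z$. This description makes no use of a spin structure. It is derived from the local model
\[
\lambda_y^2\,g_y(\omega_y)+\lambda_z^2\,g_z(\omega_z)=0,
\]
in which $\lambda_y,\lambda_z$ are the scales of the two instantons, $g_y,g_z$ are their frames, and $\omega$ is the self-dual harmonic form. For a fixed $g_z$, the frame $g_y$ ranges over a coset of $SO(2)$, and such a coset generates $H_1(SO(3);\Z)=\Z/2$.

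Let $N_0$ be the compact surface obtained by cutting off all of the ends. We cut far enough out that the discarded connections and those in $\p N_0$ restrict to elements of $U$ on $P$. The relative Chern number of $\LL_w$ on $N_0$ is then the signed count of points in $N\cap V_w$.

The loops $\gamma_{y,z}$ are homotopic to each other, by moving $y$ and $z$ inside $Z$, and twice any of them is null-homotopic. These homotopies pass through connections that are trivial on $P$. As the number of pairs $\{y,z\}$ is odd, we can enlarge $N_0$ to a surface in $\B^*$ bounded by a single loop $\gamma_{y,z}$ without changing the relative Chern number. That number is odd by Lemma \ref{L:odd}.
\end{proof}

Lemmas \ref{L:neck} and \ref{L:ends} contradict each other, which proves Theorem \ref{T:wu}.


\section{Proof of Theorem \ref{T:main}}\label{S:main}
We begin with the relevant definite manifolds. The filling of $-Y_n$ below goes back to Cochran and Gompf \cite{CG}.

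\begin{lemma}\label{L:cob}
Both $Y_n$ and $-Y_n$ bound definite manifolds. Moreover, there is a simply connected definite cobordism $C$ from $Y_n$ to $Y_{n+2}$ whose Wu class is represented by a sphere of square $-2$.
\end{lemma}

\begin{proof}
The manifold $Y_n$ is obtained by $(-1)$--surgery on $n$ parallel copies of $K$ with zero linking numbers, and the trace of this surgery is definite. Next, $K$ can be unknotted by changing positive crossings. Each change is achieved by a $(-1)$--framed 2-handle attached along a circle having linking number zero with $K$. These handles form a definite cobordism from $Y_n$ to $S^3$, and adding a ball gives a definite manifold with boundary $-Y_n$.

To obtain $C$, attach two $(-1)$--framed 2-handles to $[0,1]\times Y_n$ along parallel longitudes of $K$. They give a basis $e_1,e_2$ of $H_2(C)$ with $e_i\cdot e_j=-\delta_{ij}$. Their cores and the annulus between the longitudes form a sphere in the characteristic class $e_1-e_2$. In $\pi_1(Y_n)$, the meridian of $K$ is a normal generator and equals the $n$--th power of the longitude. The longitude is trivial in $\pi_1(C)$, hence $C$ is simply connected.
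\end{proof}

For $Y=\pm Y_n$, define
\[
\ell(Y)=\max_P\;\ell(P,w),
\]
where $P$ ranges over the definite manifolds with $\p P=Y$ and $w$ is a Wu class of $P$. The maximum is attained because the levels take only finitely many values. Call $P$ \emph{optimal} if it attains the maximum.

\begin{lemma}\label{L:order}
We have $\ell(-Y_n)=\infty$ for all odd $n$, and
\[
\ell(Y_1)<\ell(Y_3)<\ell(Y_5)<\cdots<\infty .
\]
\end{lemma}

\begin{proof}
Theorem \ref{T:wu} says that $\ell(Y_n)$ is finite. In particular, $\RR(Y_n)$ is not empty, so $\RR(-Y_n)$ is empty by \eqref{E:parity} and $\ell(-Y_n)=\infty$.

Let $P$ be optimal for $Y_n$, with Wu class $w$, and let $C$ be as in Lemma \ref{L:cob}. Then $w+e_1-e_2$ is a Wu class of $P\cup C$, and Lemmas \ref{L:sphere} and \ref{L:mono} give
\[
\ell(Y_{n+2})\;\ge\;\ell(P\cup C,w+e_1-e_2)\;=\;\ell(P\cup C,w)\;>\;\ell(P,w)\;=\;\ell(Y_n).\qedhere
\]
\end{proof}

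Suppose that there is a non-trivial relation $\sum c_n\,[Y_n]=0$ in $\Theta^3_H$, where the sum is over finitely many odd $n$. Let $m$ be the smallest index with $c_m\ne 0$. Changing signs if necessary, assume that $c_m>0$. Attach 3-handles to a homology ball bounded by the connected sum so as to separate the summands. We obtain a manifold $W$ with $H_1(W;\Z)=H_2(W;\Z)=0$ whose boundary consists of $|c_n|$ copies of $\sign(c_n)\,Y_n$ for each $n$.

Leave one copy of $Y_m$ open, and cap off each of the remaining boundary components with an optimal manifold $P_i$. The boundary of $P_i$ is either $-Y_m$ or $\pm Y_n$ with $n>m$. Therefore, by Lemma \ref{L:order}, its Wu class $w_i$ satisfies
\[
\ell(P_i,w_i)>\ell(Y_m).
\]
The resulting manifold $P$ is definite, has boundary $Y_m$, and has Wu class $w=\sum w_i$. The complement of each $P_i$ in $P$ is a definite cobordism from $\p P_i$ to $Y_m$. It follows from \eqref{E:sum} and Lemma \ref{L:mono} that
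\[
\ell(P,w)\;\ge\;\min_i\,\ell(P,w_i)\;\ge\;\min_i\,\ell(P_i,w_i)\;>\;\ell(Y_m),
\]
where a minimum over the empty set is $\infty$. This contradicts the definition of $\ell(Y_m)$ and proves the first statement of Theorem \ref{T:main}.

For the second statement, we will use two properties of Daemi's invariant $\Gamma_Y(1)$; see \cite[Theorems 3 and 6]{Dae}. First, it does not increase along a definite cobordism. Second, its value on a non-empty connected sum of spheres $\Sigma(p,q,pqn-1)$ is $1/(4pq(pqn-1))$, where $n$ is the largest index that occurs, while its value on $S^3$ is $\infty$.

Any relation involving both families can be written as $[A]-[A']=[R]$. Here, $A$ and $A'$ are connected sums of spheres $\Sigma(p,q,pqn-1)$ having no summand in common, and $R$ is a connected sum of spheres $\pm Y_n$ with $n$ odd. Both $R$ and $-R$ bound definite manifolds by Lemma \ref{L:cob}. Hence there are definite cobordisms between $A$ and $A'$ in both directions, and $\Gamma_A(1)=\Gamma_{A'}(1)$. This forces both sums $A$ and $A'$ to be empty, and the relation is then trivial by the first statement. Theorem \ref{T:main} follows.


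\end{document}
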